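\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ai}{Ai}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Soft edge universality for orthogonal polynomial ensembles in several real variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
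\maketitle

\begin{abstract}
The polynomials of total degree at most $n$ on $\R^d$, with a varying weight $e^{-2nQ}$, define a determinantal point process. For $d=1$ it is the eigenvalue process of a unitary invariant random matrix. We prove soft edge universality in every dimension: at each regular edge point, the correlation kernel converges on the scale $n^{-2/3}$ to the $d$-dimensional Airy kernel. For smooth convex $Q$ we also locate the edge, and we show that all of its points are regular when the Hessian of $Q$ is positive definite. No symmetry or product structure is assumed, and no Christoffel-Darboux formula enters the proof.
\end{abstract}

\section{Introduction}

\paragraph{The model}

Fix $d\ge1$. Let $\cP_n$ be the space of complex polynomials in $d$ variables of total degree at most $n$, and let $N=\binom{n+d}{d}$ be its dimension. We study $N$ random points $x^{(1)},\dots,x^{(N)}\in\R^d$ with joint density
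\begin{equation}\label{jpdf}
\frac1{Z_n}\Big|\det\big((x^{(i)})^\beta\big)_{1\le i\le N,\ |\beta|\le n}\Big|^2\prod_{i=1}^N w(x^{(i)})\,e^{-2nQ(x^{(i)})}.
\end{equation}
Our standing assumptions are that
\begin{equation}\label{assume}
Q\in C^2(\R^d),\qquad \lim_{|x|\to\infty}\frac{Q(x)}{\log|x|}=+\infty,
\end{equation}
and that $w$ is continuous and lies between two positive constants. The process \eqref{jpdf} is determinantal, with correlation kernel
\begin{equation}\label{kernel}
K_n(x,y)=\sum_{i=1}^Np_i(x)p_i(y)\sqrt{w(x)w(y)}\,e^{-n(Q(x)+Q(y))},
\end{equation}
where $p_1,\dots,p_N$ is any real orthonormal basis of $\cP_n$ for the weight $we^{-2nQ}$. Ensembles of this type arise in complex geometry \cite{Berman} and in numerical integration \cite{BH}.

\paragraph{The model and pluripotential theory}

The macroscopic behavior of the points is governed by the weighted extremal function \cite[Appendix B]{ST}. We define it for a continuous degree parameter $t\ge0$ by
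\begin{equation}\label{Vt}
V_t(z)=\sup\Big\{\frac1n\log|p(z)| : n\ge1,\ \deg p\le tn,\ |p|\le e^{nQ}\text{ on }\R^d\Big\},\qquad z\in\C^d,
\end{equation}
and we write $V=V_1$. By a theorem of Berman, Boucksom and Witt Nystr\"om \cite{BBW}, applied on a large ball, $N^{-1}K_n(x,x)dx$ converges to the normalized Monge-Amp\`ere measure of $V$. This measure is carried by the \emph{droplet}
\begin{equation}
\cS=\{x\in\R^d : V(x)=Q(x)\},
\end{equation}
outside of which $K_n(x,x)$ is exponentially small. The boundary $\partial\cS$ is the soft edge of the ensemble.

\paragraph{Goal of the paper}

For $d=1$, the Airy kernel appears at endpoints where the limiting density vanishes like a square root. This was proved for real analytic $Q$ in \cite{DKMVZ}; see \cite{MM,LL} for non-analytic fields. Berman and Ortega-Cerd\`a \cite[Section 1]{BOC} recall the bulk and edge limits in one variable and pose universality in higher dimensions as an open problem. We treat its soft edge part.

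For $d\ge2$, Kro\'o and Lubinsky obtained bulk limits on the ball and the simplex \cite{KL1} and the hard edge limit on the ball \cite{KL2}. See \cite{Huang} for recent work on bulk limits, and \cite{BOC,MV} for bounds on the kernel. Edge limits for weights on $\C^d$ are of a different, error function, type \cite{Molag}. At a soft edge in $\R^d$, the only case known to us is that of quadratic $Q$, where \eqref{jpdf} with $w=1$ describes fermions in a harmonic trap. The edge kernel of trapped fermions was found by Dean, Le Doussal, Majumdar and Schehr \cite{DLMS}; see also \cite{HZZ}. Deleporte and Lambert \cite{DL} proved that it is universal for spectral projections of Schr\"odinger operators. For non-quadratic $Q$, however, no such operator is attached to \eqref{kernel}.

The main obstacle is that the Christoffel-Darboux formula in $d$ variables involves on the order of $n^{d-1}$ polynomials, so it does not reduce the problem to a few terms. Claeys and Wang \cite{CW} faced the absence of such a formula in a biorthogonal ensemble on the line. They aim directly at the integral form $\int_0^\infty\Ai(x+s)\Ai(y+s)ds$ of the Airy kernel. They make $t=j/n$ a parameter of the equilibrium problem and sum over the degree $j$, as was done at a hard edge in \cite{WZ}. Where an exponential has to act as a polynomial, they truncate its Taylor series. We too aim at the integral form, and we use a sum over degrees and a truncated exponential in one step, the lower bound on $V$ for convex fields. The input of \cite{CW}, namely Riemann-Hilbert asymptotics of the individual polynomials, is not available here, and we work with estimates along complex curves.

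\subsubsection*{Statement of results}

We write $x=(x_1,x')\in\R\times\R^{d-1}$ and $e_1=(1,0)$. The dot product is extended bilinearly to $\C^d$. The $d$-dimensional Airy kernel is
\begin{equation}\label{KAi}
K_{\Ai}(x,y)=\int_{\R^{d-1}}\int_0^\infty \Ai(x_1+|k|^2+s)\Ai(y_1+|k|^2+s)\,e^{ik\cdot(x'-y')}\,\frac{ds\,dk}{(2\pi)^{d-1}}.
\end{equation}
Square root behavior is expressed through the function
\begin{equation}\label{Phi}
\Phi(x+iy)=\inf_{s>0}\Big(\frac{|y|^2}{4s}-sx_1+\frac{s^3}3\Big),\qquad x,y\in\R^d,
\end{equation}
which is homogeneous of degree $3/2$.

\begin{definition}
A point $x_0\in\partial\cS$ is a \emph{regular edge point} if there are $A\in GL_d(\R)$ and $\alpha>0$ such that
\begin{equation}\label{regular}
V(x_0+Az)=Q(x_0)+\nabla Q(x_0)\cdot A\Re z+\Phi(z)+\bigO(|z|^{3/2+\alpha})\qquad\text{as $z\to0$ in $\C^d$.}
\end{equation}
\end{definition}

For $d=1$ we have $\Phi(z)=-\frac23\Re z^{3/2}$, and $V$ is the logarithmic potential of the equilibrium measure up to sign and an additive constant. Thus \eqref{regular} is the familiar behavior at a square root endpoint.

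\begin{theorem}\label{thm:airy}
Let $Q$ satisfy \eqref{assume}, and let $x_0$ be a regular edge point, with $A$ as in \eqref{regular}. Then
\begin{equation}\label{limAiry}
\lim_{n\to\infty}\frac{|\det A|}{n^{2d/3}}\,K_n\Big(x_0+\frac{Ax}{n^{2/3}},\,x_0+\frac{Ay}{n^{2/3}}\Big)=K_{\Ai}(x,y),
\end{equation}
uniformly for $x,y$ in compact subsets of $\R^d$.
\end{theorem}

In particular, all correlation functions of the rescaled process converge locally uniformly.

For $d\ge2$, the function $V$ solves a degenerate nonlinear obstacle problem, so it is not obvious that regular edge points exist. Our second theorem verifies \eqref{regular} for convex fields. To parameters $(x,u,v)\in(\R^d)^3$ we associate the ellipse
\begin{equation}\label{ellipse}
\gamma(\theta)=x-u(1-\cos\theta)+v\sin\theta,
\end{equation}
which is a segment if $v=0$, and we set
\begin{equation}\label{LT}
\cL(x,u,v)=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{Q(\gamma(\theta))-Q(x)-v\cdot\nabla Q(x)\sin\theta}{1-\cos\theta}\,d\theta,\qquad T(x)=-\min_{u\in\R^d}\cL(x,u,0).
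\end{equation}

\begin{theorem}\label{thm:convex}
Let $Q$ be convex and $C^\infty$, and let it satisfy \eqref{assume}.
\begin{enumerate}[label=(\alph*)]
\item The function $T$ is well defined and continuous, and $\cS=\{T\le1\}$. In particular $T=1$ on $\partial\cS$.
\item Let $T(x_0)=1$, let $u_0$ minimize $\cL(x_0,\cdot,0)$, and suppose that
\begin{equation}\label{M}
M=\frac1{2\pi}\int_{-\pi}^\pi(1+\cos\theta)\,\nabla^2Q\big(x_0-u_0(1-\cos\theta)\big)\,d\theta
\end{equation}
is positive definite. Then $x_0$ is a regular edge point, near which $\partial\cS$ is a smooth hypersurface. In \eqref{regular} one can take $\alpha=1/2$ and any $A$ with
\begin{equation}\label{A}
A^{\mathsf T}MA=\frac{I}{2\lambda},\qquad Ae_1=\frac{u_0}{2\lambda^2},\qquad\text{where}\quad\lambda=\Big(\frac{u_0\cdot Mu_0}2\Big)^{1/3}.
\end{equation}
\end{enumerate}
\end{theorem}

Here $u_0\ne0$ because $\cL(x_0,0,0)=0$. A matrix $A$ is obtained by completing $u_0/(2\lambda^2)$ to an $M$-orthogonal basis of vectors of equal $M$-length. The matrix $M$ is positive definite as soon as $\nabla^2Q$ is so at one point of the segment $[x_0-2u_0,x_0]$. The two theorems therefore give the following.

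\begin{cor}
If $Q\in C^\infty(\R^d)$ satisfies \eqref{assume} and has a positive definite Hessian everywhere, then \eqref{limAiry} holds at every $x_0\in\partial\cS$, with $A$ given by \eqref{A}.
\end{cor}

Theorem \ref{thm:airy} does not require convexity, but we do not determine which edge points of a non-convex field are regular. Already for $d=1$ some of them need not be.

\subsubsection*{Outline and heuristics of the proofs}

The kernel \eqref{KAi} represents the projection on the negative spectrum of $H=-\Delta+x_1$. Heuristically, $H$ measures the degree: the spectral variable $s$ in \eqref{KAi} is proportional to $(n-j)/n^{1/3}$. The classical trajectories of $H$ are parabolas. In Section \ref{sec:prelim} we relate them to $\Phi$ and collect some rough bounds.

Section \ref{sec:airy} contains the proof of Theorem \ref{thm:airy}. A rescaled polynomial, restricted to a parabola and multiplied by a phase, has essentially only non-negative frequencies. This yields an approximate reproducing identity, which takes the place of the Christoffel-Darboux formula. It also shows that limits of polynomials have no positive spectrum for $H$. Conversely, every function with negative spectrum is such a limit, by a $\bar\partial$-correction. The use of normal families at the soft edge goes back, for $d=1$, to Levin and Lubinsky \cite{LL}. Corrections with the extremal function as a weight were used for kernel bounds in \cite{BOC}.

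In Section \ref{sec:convex} we prove Theorem \ref{thm:convex}. The parabolas are now limits of thin ellipses. Restricting polynomials to an ellipse bounds $V$ from above. For the lower bound we move an exponential along the ellipse. Its $j$-th Fourier coefficient involves only the exponential series truncated at order $j$, so it is controlled by $V_{j/n}$, and we sum over $j$. The ellipses are weighted analogues of the extremal ellipses of convex bodies \cite{BLM}, which derive from Lempert's stationary discs \cite{Lempert}.

\section{Extremal function and the Airy space}\label{sec:prelim}

We write $\br z=1+|z|$. The norms $\|\cdot\|_2$, $\|\cdot\|_\infty$ and the inner product $(f,g)=\int f\bar g$ always refer to $\R^d$. The constants $C,c>0$ do not depend on $n$ and may change from line to line.

\subsection{Rough bounds}

\begin{lemma}\label{lem:rough}
\begin{enumerate}[label=(\alph*)]
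\item For each $z$, the function $t\mapsto V_t(z)$ is finite and non-decreasing on $[0,\infty)$, and concave on $(0,\infty)$. Moreover $V(z)\le\log\br z+C$.
\item For $x$ in a compact subset of $\R^d$ and $|y|\le1$, we have $V(x+iy)\le Q(x)+C|y|^{1/2}$.
\item There is $R\ge2$ such that every $f=pe^{-nQ}$ with $p\in\cP_n$ satisfies
\[
|f(x)|\le|x|^{-n}\|f\|_\infty\quad\text{for }|x|\ge R,\qquad \|f\|_\infty\le Cn^d\|f\|_2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Constant polynomials give $V_t\ge\min Q$. The Bernstein-Walsh inequality $|p(z)|\le(C\br z)^{\deg p}\max_{[-1,1]^d}|p|$ gives the upper bounds. If $p$ and $q$ are admissible in \eqref{Vt} for $(t,n)$ and $(t',n')$, then $p^{n'}q^n$ is admissible for $(\frac{t+t'}2,2nn')$. So $V_t(z)$ is midpoint concave in $t$. Being monotone, it is concave.

(b) A polynomial $q$ of degree at most $n$ in one variable satisfies $|q(is)|\le e^{n|s|/r}\max_{[-r,r]}|q|$ for real $s$, again by the Bernstein-Walsh inequality. Apply this on the line through $x$ in the direction $y$, with $r=|y|^{1/2}$.

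(c) By definition, $|p|\le\|f\|_\infty e^{nV}$ on $\C^d$. The first bound then follows from (a) and \eqref{assume}. Hence, if $f\neq0$, the maximum of $|f|$ is attained at some $x$ with $|x|<R$. By (b), $|p|\le C\|f\|_\infty e^{nQ(x)}$ on the complex ball of radius $n^{-2}$ around $x$. Cauchy's estimate shows that $|f|\ge\frac12\|f\|_\infty$ on a real ball of radius $cn^{-2}$, which gives the second bound.
\end{proof}

The upper semicontinuous regularization $V^*$ of $V$ is plurisubharmonic. It obeys the upper bounds in (a) and (b). It also satisfies \eqref{regular} whenever $V$ does, since $\Phi$ is upper semicontinuous.

\subsection{Parabolas and the function $\Phi$}

For $x,\xi\in\R^d$, $z\in\C^d$, $\tau\in\C$ and $s\ge0$, put
\begin{align}
a(\xi,\tau)&=2\tau\xi-\tau^2e_1,\\
W(x,\xi,\tau)&=\tau(|\xi|^2-x_1)-2\tau^2\xi_1+\tfrac23\tau^3,\\
\Theta(z,\xi,\tau)&=(\xi-\tau e_1)\cdot z-\tau|\xi|^2+\tau^2\xi_1-\tfrac13\tau^3,\\
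\Lambda_z(s,\xi)&=-\xi\cdot\Im z-s(\Re z_1+|\xi|^2)+\tfrac13s^3.
\end{align}
We often abbreviate $a=a(\xi,\tau)$. The function $W$ is the action along the parabola $x+a$. For real $t$, direct computation gives
\begin{gather}
\partial_\tau W(x,\xi,t)=|\xi-te_1|^2-x_1-a_1(\xi,t),\label{id1}\\
\Theta(x+a,\xi,\tau)=\xi\cdot x+W(x,\xi,\tau),\qquad \nabla_\xi\Theta(z,\xi,\tau)=z-a,\label{id2}\\
-\Im\Theta(z,\xi,t-is)=\Lambda_z(s,\xi-te_1),\qquad \Phi(z)=\inf_{s>0}\max_{\xi\in\R^d}\Lambda_z(s,\xi).\label{id3}
\end{gather}

\begin{lemma}\label{lem:Phi}
\begin{enumerate}[label=(\alph*)]
\item If $x,\xi\in\R^d$ and $\Im\tau\ge0$, then $\Phi(x+a(\xi,\tau))\le\Im W(x,\xi,\tau)$.
\item For every $z\in\C^d$ there are $s_*\ge0$ and $\xi_*\in\R^d$, both of size $\bigO(|z|^{1/2})$, such that
\begin{gather}
\Im z=-2s_*\xi_*,\qquad \Phi(z)=s_*(|\xi_*|^2-\Re z_1)+\tfrac13s_*^3,\label{saddle1}\\
\Lambda_z(s,\xi_*)\ge\Phi(z)+\tfrac13|s-s_*|^3\qquad\text{for all }s\ge0.\label{saddle2}
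\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For real $\tau$ the claim is that $\Phi\le0$ on $\R^d$, which follows by letting $s\to0$ in \eqref{Phi}. Let $\tau=t+is$ with $s>0$. The point $x+a$ has imaginary part $2s(\xi-te_1)$, and its first coordinate has real part $x_1+a_1(\xi,t)+s^2$. Using this value of $s$ in \eqref{Phi}, together with \eqref{id1}, we find
\[
\Phi(x+a)\le s\,\partial_\tau W(x,\xi,t)-\tfrac23s^3=\Im W(x,\xi,\tau).
\]

(b) Write $z=x+iy$. Let $\xi_*$ maximize the $C^1$ function $-\xi\cdot y-\frac23(x_1+|\xi|^2)_+^{3/2}$, and put $s_*=(x_1+|\xi_*|^2)_+^{1/2}$. The critical point equation is $y=-2s_*\xi_*$. If $|\xi_*|^2>2|z|$, then $s_*^2\ge|\xi_*|^2/2$ and so $|y|\ge\sqrt2|\xi_*|^2>|z|$, which is impossible. Hence $|\xi_*|^2\le2|z|$ and $s_*^2\le3|z|$.

The difference $\Lambda_z(s,\xi_*)-\Lambda_z(s_*,\xi_*)$ equals $\frac13(s-s_*)^2(s+2s_*)$ if $s_*>0$, and is at least $s^3/3$ if $s_*=0$. In both cases it is at least $\frac13|s-s_*|^3$. By \eqref{id3}, this implies $\Phi(z)\ge\Lambda_z(s_*,\xi_*)$. Equality holds for $s_*>0$ because $\xi_*$ maximizes $\Lambda_z(s_*,\cdot)$. It holds for $s_*=0$ because then $y=0$ and $\Phi(z)\le0=\Lambda_z(0,\xi_*)$. This proves \eqref{saddle1} and \eqref{saddle2}.
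\end{proof}

\subsection{The Airy space}

We use two standard facts about the self-adjoint Stark operator $H=-\Delta+x_1$ on $L^2(\R^d)$; see \cite{AH}. First, $H$ is diagonalized by the functions $\Ai(x_1+|k|^2+s)e^{ik\cdot x'}$, $(s,k)\in\R\times\R^{d-1}$, on which it acts as multiplication by $-s$. Hence $H$ has no eigenvalues, and its spectral subspace $\cA$ for $(-\infty,0)$ consists of continuous functions and has reproducing kernel $K_{\Ai}$. Second, if $\psi(x)=\int\chi(\xi)e^{i\xi\cdot x}d\xi$ with $\chi\in C_c^\infty(\R^d)$, then
\[
(e^{-i\tau H}\psi)(x)=\int\chi(\xi)e^{i\Theta(x,\xi,\tau)}d\xi,\qquad\tau\in\R.
\]

Let $\cK_\pm$ be the set of functions $\kappa(\tau)=\frac1{2\pi}\int\hat\kappa(s)e^{is\tau}ds$ with $\hat\kappa$ smooth and compactly supported in $\{\pm s>0\}$. Such a $\kappa$ is entire, and it decays faster than any power of $|\tau|$ in the half-plane $\pm\Im\tau\ge0$. Let $\cD_\pm$ be the linear span of the functions
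\begin{equation}\label{h}
h(x)=(\hat\kappa(H)\psi)(x)=\int_\R\int_{\R^d}\kappa(\tau)\chi(\xi)e^{i\Theta(x,\xi,\tau)}d\xi\,d\tau,\qquad\kappa\in\cK_\pm,\quad\chi\in C_c^\infty(\R^d).
\end{equation}
By the spectral theorem, $\cD_-$ is dense in $\cA$ and $\cD_+$ is dense in $\cA^\perp$.

\begin{lemma}\label{lem:growth}
Every $h\in\cD_-$ extends to an entire function, and $|h(z)|\le C_m\br z^{-m}e^{\Phi(z)}$ on $\C^d$ for every $m$.
\end{lemma}

\begin{proof}
For real $x$, \eqref{id3} shows that $e^{i\Theta}$ is bounded in each strip $-s\le\Im\tau\le0$. We may therefore move the $\tau$-integral in \eqref{h} to $\R-is$, for any $s>0$. By \eqref{id3}, the new integral converges locally uniformly when $x$ is replaced by $z\in\C^d$. It thus defines the entire extension of $h$, and
\[
|h(z)|\le C\exp\max_\xi\Lambda_z(s,\xi)
\]
with $C$ independent of $s$. Minimizing over $s$ gives $|h|\le Ce^\Phi$.

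By \eqref{id2}, $z_je^{i\Theta}=(-i\partial_{\xi_j}+a_j)e^{i\Theta}$. The class $\cK_-$ is stable under multiplication by $\tau$, so an integration by parts in $\xi$ shows that $z_jh\in\cD_-$. The bound just proved therefore applies to $z^\beta h$ for every multi-index $\beta$.
\end{proof}

\section{Airy kernel}\label{sec:airy}

We now prove Theorem \ref{thm:airy}. Affine changes of variables preserve $\cP_n$, and \eqref{kernel} is unchanged if a constant is added to $Q$ or to $\log w$. We may therefore assume that $x_0=0$, $A=I$, $Q(0)=0$ and $w(0)=1$. We may also assume $\alpha\le1/2$. Put $b=\nabla Q(0)$ and $\varepsilon=n^{-2/3}$, and define
\begin{gather*}
\cF_n=\{z\mapsto p(\varepsilon z)e^{-n\varepsilon b\cdot z}:p\in\cP_n\},\\
\rho_n(x)=\sqrt{w(\varepsilon x)}\,e^{-n(Q(\varepsilon x)-\varepsilon b\cdot x)},\qquad \varphi_n(z)=n\big(V^*(\varepsilon z)-\varepsilon b\cdot\Re z\big).
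\end{gather*}
Then $k_n(x,y)=\varepsilon^dK_n(\varepsilon x,\varepsilon y)$ is the reproducing kernel of the subspace $\rho_n\cF_n$ of $L^2(\R^d)$.

Let $r_n=n^\delta$, where $\delta>0$ is so small that $n(\varepsilon r_n)^{3/2+\alpha}\to0$. Then also $n(\varepsilon r_n)^2\to0$, so \eqref{regular} and \eqref{assume} give
\begin{equation}\label{close}
\sup_{z\in\C^d,\ |z|\le r_n}|\varphi_n(z)-\Phi(z)|\to0,\qquad\sup_{x\in\R^d,\ |x|\le r_n}|\rho_n(x)-1|\to0.
\end{equation}
Throughout the section $n$ is large, and $\bigO(n^{-\infty})$ means $\bigO(n^{-m})$ for every $m$. We state three lemmas, deduce the theorem from them, and then prove them.

\begin{lemma}\label{lem:bound}
There are $C,m$ such that $|F(x)|\le C\br x^m\|\rho_nF\|_2$ for all $F\in\cF_n$ and all real $x$ with $|x|\le r_n$.
\end{lemma}

\begin{lemma}\label{lem:weak}
Let $F_n\in\cF_n$, and suppose that $\rho_nF_n\to F$ weakly in $L^2(\R^d)$ along a subsequence. Then $F\in\cA$, and $F_n\to F$ locally uniformly on $\R^d$ along that subsequence.
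\end{lemma}

\begin{lemma}\label{lem:strong}
For every $h\in\cA$ there are $F_n\in\cF_n$ with $\|\rho_nF_n-h\|_2\to0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:airy}]
Let $y_n\to y$ in $\R^d$. The norm of $k_n(\cdot,y_n)$ equals the norm of evaluation at $y_n$ on $\rho_n\cF_n$, so it is bounded by Lemma \ref{lem:bound}. Let $F$ be a weak limit point of $k_n(\cdot,y_n)$. By Lemma \ref{lem:weak}, $F\in\cA$.

Given $h\in\cA$, Lemma \ref{lem:strong} provides $h_n\in\rho_n\cF_n$ converging to $h$ in norm. By Lemma \ref{lem:weak} and \eqref{close}, they also converge locally uniformly. Along the subsequence defining $F$,
\[
(h,F)=\lim\,(h_n,k_n(\cdot,y_n))=\lim h_n(y_n)=h(y).
\]
Hence $F=K_{\Ai}(\cdot,y)$. So the whole sequence $k_n(\cdot,y_n)$ converges weakly to $K_{\Ai}(\cdot,y)$, and by Lemma \ref{lem:weak} it converges locally uniformly. Since $y_n\to y$ was arbitrary, \eqref{limAiry} follows.
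\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bound}]
Let $F\in\cF_n$ with $\|\rho_nF\|_2\le1$. By Lemma \ref{lem:rough}(c), the definition of $V$, and \eqref{close},
\begin{equation}\label{apriori}
|F(z)|\le Cn^de^{\Phi(z)},\qquad z\in\C^d,\quad|z|\le r_n.
\end{equation}
We first turn this into two approximate identities, in which the factor $n^d$ is harmless.

Put $t_n=\frac12r_n^{1/2}$. Let $x$ be real with $|x|\le r_n/2$, and let $\xi$ lie in a fixed bounded set. Then $|x+a(\xi,\tau)|\le r_n$ for all complex $|\tau|\le t_n$. By \eqref{apriori} and Lemma \ref{lem:Phi}(a), the holomorphic function $\tau\mapsto e^{iW(x,\xi,\tau)}F(x+a)$ is bounded by $Cn^d$ on the upper half of the disc $|\tau|\le t_n$. A function $\kappa\in\cK_+$ is $\bigO(n^{-\infty})$ on the upper semicircle. Cauchy's theorem therefore gives
\begin{align}
\int_{-t_n}^{t_n}\kappa(\tau)e^{iW}F(x+a)\,d\tau&=\bigO(n^{-\infty}),\label{orth}\\
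\mathrm{p.v.}\int_{-t_n}^{t_n}\kappa(\tau)e^{iW}F(x+a)\,\frac{d\tau}\tau&=i\pi\kappa(0)F(x)+\bigO(n^{-\infty}),\label{pv}
\end{align}
uniformly in $F$, $x$ and $\xi$. Both identities also hold for $\overline{F(\bar z)}$, which lies in $\cF_n$ and has the same norm.

Fix $\kappa_0\in\cK_+$ with $\kappa_0(0)=1$. From \eqref{pv} for $F$ we subtract the complex conjugate of \eqref{pv} for $\overline{F(\bar z)}$. This yields the approximate reproducing identity
\begin{equation}\label{repro}
F(x)=\int_{-t_n}^{t_n}J(x,\xi,\tau)F(x+a)\,d\tau+\bigO(n^{-\infty}),\qquad J(x,\xi,\tau)=\frac{\Im\big(\kappa_0(\tau)e^{iW(x,\xi,\tau)}\big)}{\pi\tau}.
\end{equation}
For $|\xi|\le1$ and $|\tau|\le1$ we have $|W|\le C|\tau|\br x$. Hence, for every $l$,
\begin{equation}\label{Jbound}
|J(x,\xi,\tau)|\le C_l\min\big(\br x,|\tau|^{-1}\big)\br\tau^{-l},\qquad|\xi|\le1,\quad\tau\in\R.
\end{equation}

Now let $m=d/\delta$, which exceeds $d/2$, and let $x$ maximize $|F(x)|\br x^{-m}$ on the real ball $|x|\le r_n$. It suffices to prove the estimate at this point. If $|x|\ge r_n/2$, it follows from \eqref{apriori}, because $\Phi\le0$ on $\R^d$ and $n^d=r_n^m$.

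If $|x|<r_n/2$, we average \eqref{repro} over $|\xi|\le1$. By the choice of $x$,
\[
|F(x+a)|\le\br a^m|F(x)|\le\br\tau^{2m}|F(x)|.
\]
In view of \eqref{Jbound}, the ranges $|\tau|\le c/\br x$ and $|\tau|\ge1/c$ contribute at most $\frac12|F(x)|$ if the constant $c$ is small enough. For the remaining $\tau$, the point $x+a$ runs over a ball of radius $2|\tau|$, on which $\rho_n\ge\frac12$. By the Cauchy-Schwarz inequality, the $\xi$-average of $|F(x+a)|$ is at most $C|\tau|^{-d/2}$. Therefore
\[
\tfrac12|F(x)|\le C\int_{|\tau|\ge c/\br x}|\tau|^{-1-d/2}d\tau+\bigO(n^{-\infty})\le C\br x^{d/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weak}]
We may assume $\|\rho_nF_n\|_2\le1$. By \eqref{close}, $F_n\to F$ weakly in $L^2$ of every ball. Let $x_n\to x$ in $\R^d$, and let $B$ be the unit ball. By \eqref{repro},
\[
F_n(x_n)=\frac1{|B|}\int_{-t_n}^{t_n}\int_BJ(x_n,\xi,\tau)F_n(x_n+a(\xi,\tau))\,d\xi\,d\tau+o(1).
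\]
For fixed $\tau\ne0$, the substitution $\xi\mapsto x_n+a(\xi,\tau)$ turns the inner integral into the pairing of $F_n$ with functions that have bounded support and converge in $L^2$. So the inner integral tends to $\int_BJ(x,\xi,\tau)F(x+a)d\xi$. It is $\bigO(\br\tau^{-2})$ by Lemma \ref{lem:bound} and \eqref{Jbound}. By dominated convergence, $F_n(x_n)$ has a limit that depends only on $x$. Hence $F_n$ converges locally uniformly, necessarily to a continuous representative of $F$.

It remains to show that $F\perp\cD_+$. Let $h$ be given by \eqref{h} with $\kappa\in\cK_+$. We apply \eqref{orth} to $\overline{F_n(\bar z)}$ and pass to the limit using Lemma \ref{lem:bound}:
\[
\int_\R\kappa(\tau)e^{iW(x,\xi,\tau)}\overline{F(x+a)}\,d\tau=0,\qquad x,\xi\in\R^d.
\]
Multiply by $\chi(\xi)e^{i\xi\cdot x-\sigma|x|^2}$ with $0<\sigma\le1$, and integrate over $x$ and $\xi$. The integrals converge absolutely because $F\in L^2$. Using \eqref{id2} and replacing $x$ by $x-a$, we obtain
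\[
(h_\sigma,F)=0,\qquad h_\sigma(x)=\int_\R\int_{\R^d}\kappa(\tau)\chi(\xi)e^{i\Theta(x,\xi,\tau)}e^{-\sigma|x-a|^2}d\xi\,d\tau.
\]
As $\sigma\to0$, $h_\sigma\to h$ pointwise. Every $\xi$-derivative of $\chi(\xi)e^{i(\Theta-\xi\cdot x)}e^{-\sigma|x-a|^2}$ is bounded by a constant times a power of $\br\tau$, uniformly in $x$ and $\sigma$. Integrating by parts against $e^{i\xi\cdot x}$ gives $|h_\sigma(x)|\le C\br x^{-d}$. So $h_\sigma\to h$ in $L^2$, and $(h,F)=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:strong}]
The functions whose distance to $\rho_n\cF_n$ tends to zero form a closed subspace, so we may take $h\in\cD_-$. We use H\"ormander's theorem \cite[Theorem 4.4.2]{Hormander}: if $\varphi$ is plurisubharmonic on $\C^d$ and $\omega$ is a $\bar\partial$-closed $(0,1)$-form in $L^2(e^{-\varphi})$, then $\bar\partial U=\omega$ has a solution with
\[
\int_{\C^d}|U|^2e^{-\varphi}(1+|z|^2)^{-2}\le\int_{\C^d}|\omega|^2e^{-\varphi}.
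\]
Let $\chi_n:\C^d\to[0,1]$ be smooth with uniformly bounded gradient, equal to $1$ for $|z|\le r_n/2$ and to $0$ for $|z|\ge r_n$. Take $\varphi=2\varphi_n$ and $\omega=h\bar\partial\chi_n$. By Lemma \ref{lem:growth} and \eqref{close}, the solution $U_n$ satisfies
\begin{equation}\label{Un}
\int_{\C^d}|U_n|^2e^{-2\varphi_n}(1+|z|^2)^{-2}=\bigO(n^{-\infty}).
\end{equation}

The function $F_n=\chi_nh-U_n$ is entire. Write $F_n(z)=p(\varepsilon z)e^{-n\varepsilon b\cdot z}$. By Lemma \ref{lem:rough}(a), $\int_{\C^d}|p|^2(1+|z|^2)^{-n-2}<\infty$. Monomials are orthogonal on spheres, and a monomial of degree $k$ has finite norm for this weight only if $k<n+2-d$. Hence $p\in\cP_n$, that is, $F_n\in\cF_n$.

We now estimate $F_n$ on $\R^d$. On $|z|<r_n/2$, the function $F_n-h=-U_n$ is holomorphic and obeys \eqref{Un}. By Lemma \ref{lem:growth} and \eqref{close}, the bound \eqref{Un} also holds for $F_n$ itself if the integral is restricted to $|z|\ge r_n/4$. Let $x$ be real with $|x|\le R/\varepsilon$. By Lemma \ref{lem:rough}(b), $e^{\varphi_n}\le C/\rho_n(x)$ on the complex ball of radius $n^{-2}$ around $x$. The mean value inequality on this ball loses only a power of $n$. Thus, uniformly in $x$,
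\[
\rho_n|F_n-h|=\bigO(n^{-\infty})\quad\text{for }|x|\le\frac{r_n}3,\qquad \rho_n|F_n|=\bigO(n^{-\infty})\quad\text{for }\frac{r_n}3\le|x|\le\frac R\varepsilon.
\]
In particular $\rho_nF_n$ is uniformly bounded for $|x|\le R/\varepsilon$. By Lemma \ref{lem:rough}(c), its $L^2$ norm over $|x|\ge R/\varepsilon$ is then exponentially small. Together with \eqref{close}, these estimates give $\rho_nF_n\to h$ in $L^2(\R^d)$.
\end{proof}

\section{Convex external fields}\label{sec:convex}

\subsection{Preliminaries}

In this section $Q$ is convex and $C^\infty$. The numerator in \eqref{LT} vanishes to second order at $\theta=0$, so $\cL$ is smooth. It is even in $v$ and convex in $u$, and
\begin{equation}\label{dL}
\partial_u\cL=-\frac1{2\pi}\int_{-\pi}^\pi\nabla Q(\gamma)\,d\theta,\qquad\partial_v\cL=\frac1{2\pi}\int_{-\pi}^\pi\big(\nabla Q(\gamma)-\nabla Q(x)\big)\cot\frac\theta2\,d\theta.
\end{equation}
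We call an ellipse \emph{balanced} if $\partial_u\cL=0$.

By convexity and \eqref{assume}, $Q(x)\ge c|x|-C$. For $v=0$, the integrand in \eqref{LT} divided by $|u|$ is at least $-|\nabla Q(x)|$. For $\theta\ne0$, its lower limit as $|u|\to\infty$ with $x$ bounded is at least $c$. By Fatou's lemma, $\cL(x,u,0)\to\infty$ as $|u|\to\infty$, locally uniformly in $x$. So the minimum in \eqref{LT} is attained and $T$ is continuous.

To an ellipse $\gamma$ we associate the functions
\begin{equation}
g(\theta)=i\theta+\sum_{k\ge0}g_ke^{-ik\theta},\qquad\eta(\theta)=\sum_{k\ge0}\eta_ke^{-ik\theta},\qquad\Im\theta\le0,
\end{equation}
determined by $\Re g=Q\circ\gamma$ and $\Re\eta=\nabla Q\circ\gamma$ on $\R$, and by $\Im g(0)=0$, $\eta_0\in\R^d$. They are holomorphic for $\Im\theta<0$ and smooth up to the real line, jointly in $\theta$ and the parameters. The ellipse is balanced exactly when $\eta_0=0$. We claim that, for real $\theta$,
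\begin{equation}\label{conj}
\frac d{d\theta}\Im g=1+\cL(\gamma,-\gamma'',\gamma'),\qquad\Im\eta=(\partial_v\cL)(\gamma,-\gamma'',\gamma').
\end{equation}
Indeed, let $f+i\tilde f$, with $f,\tilde f$ real and smooth, be a power series in $e^{-i\theta}$ with real constant term. Then
\[
\tilde f(0)=\frac1{2\pi}\int_{-\pi}^\pi(f(\theta)-f(0))\cot\frac\theta2\,d\theta,\qquad\tilde f'(0)=\frac1{2\pi}\int_{-\pi}^\pi\frac{f(\theta)-f(0)-f'(0)\sin\theta}{1-\cos\theta}\,d\theta,
\]
as one checks on $f=\cos k\theta$ and $f=\sin k\theta$. This gives \eqref{conj} at $\theta=0$. The general case follows because $\gamma(\theta+\cdot)$ is the ellipse with parameters $(\gamma(\theta),-\gamma''(\theta),\gamma'(\theta))$. For a segment, that is for $v=0$, \eqref{conj} implies
\begin{equation}\label{gseg}
\Re g(-is)=Q(x)+s\big(1+\cL(x,u,0)\big)+\bigO(s^2),\qquad s\searrow0,
\end{equation}
locally uniformly in $x$ and $u$.

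Finally, for $z\in\C^d$ and $s\ge0$ we define
\begin{equation}
\Psi(z,\theta)=g(\theta)+\eta(\theta)\cdot(z-\gamma(\theta)),\qquad G_z(s)=\max_{t\in\R}\Re\Psi(z,t-is).
\end{equation}
The function $G_z$ is continuous, and it is convex by Hadamard's three lines theorem. Since the graph of $Q$ lies above its tangent planes,
\begin{equation}\label{tangent}
\Re\Psi(y,\theta)=Q(\gamma(\theta))+\nabla Q(\gamma(\theta))\cdot(y-\gamma(\theta))\le Q(y),\qquad y\in\R^d,\quad\theta\in\R.
\end{equation}

\subsection{Proof of Theorem \ref{thm:convex}}

We need two lemmas, which are proved at the end of the section. The lower bound in the first one can also be viewed as an instance of Kiselman's minimum principle \cite{Kiselman}.

\begin{lemma}\label{lem:twosided}
\begin{enumerate}[label=(\alph*)]
\item For every ellipse and every $\theta$ with $\Im\theta\le0$, we have $V(\gamma(\theta))\le\Re g(\theta)$.
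\item For every balanced ellipse and every $z\in\C^d$, we have $V(z)\ge\inf_{s\ge0}G_z(s)$.
\end{enumerate}
\end{lemma}

The second lemma concerns the situation of Theorem \ref{thm:convex}(b). After the affine change of variables $x\mapsto x_0+Ax$ and the addition of a constant to $Q$, we have
\begin{equation}\label{normal}
x_0=0,\qquad Q(0)=0,\qquad A=I,\qquad M=\frac I{2\lambda},\qquad u_0=2\lambda^2e_1.
\end{equation}
As before we put $b=\nabla Q(0)$.

\begin{lemma}\label{lem:expand}
Assume \eqref{normal}.
\begin{enumerate}[label=(\alph*)]
\item For small $v$ there is $u(v)=u_0+\bigO(|v|^2)$ such that the ellipse with parameters $(0,u(v),v)$ is balanced. Moreover $T$ is smooth near $0$, and $\nabla T(0)=\lambda e_1$.
\item Write $v=2\lambda\xi$, $\tau=\lambda\theta$ and $\varrho=|x|^{1/2}+|u-u_0|^{1/2}+|v|+|\theta|$. As $\varrho\to0$ with $\Im\theta\le0$,
\begin{gather*}
\gamma(\theta)=x+a(\xi,\tau)+\bigO(\varrho^4),\qquad\eta(\theta)=b+i(\xi-\tau e_1)+\bigO(\varrho^2),\\
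g(\theta)=b\cdot\gamma(\theta)+iW(x,\xi,\tau)+\bigO(\varrho^4).
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
We use repeatedly that
\begin{equation}\label{gammaim}
\gamma(-is)=x+u(\cosh s-1)-iv\sinh s.
\end{equation}

(a) Let $y\in\R^d$, and let $u$ minimize $\cL(y,\cdot,0)$. Suppose first that $T(y)>1$. The segment with parameters $(y-u(\cosh s-1),u,0)$ satisfies $\gamma(-is)=y$. By Lemma \ref{lem:twosided}(a) and \eqref{gseg},
\[
V(y)\le Q(y)+s(1-T(y))+\bigO(s^2),
\]
which is less than $Q(y)$ for small $s>0$.

Suppose next that $T(y)\le1$, and take the balanced segment $(y,u,0)$. Then $G_y(0)=Q(y)$ by \eqref{tangent}. By \eqref{gseg} and \eqref{gammaim}, $G_y(s)\ge Q(y)+s(1-T(y))-Cs^2$ for small $s$. The convex function $G_y$ therefore has its minimum at $s=0$. Lemma \ref{lem:twosided}(b) gives $V(y)\ge Q(y)$, so $y\in\cS$.

(b) Assume \eqref{normal}. By part (a) and Lemma \ref{lem:expand}(a), $\partial\cS$ is a smooth hypersurface through $0$ near that point. We must show that
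\begin{equation}\label{goal}
V(z)=b\cdot\Re z+\Phi(z)+\bigO(|z|^2),\qquad z\to0.
\end{equation}
Let $s_*$ and $\xi_*$ be associated to $z$ by Lemma \ref{lem:Phi}(b).

For the upper bound, put $s=s_*/\lambda$ and take the ellipse with $u=u_0$, $v=2\lambda\xi$ and
\[
x=\Re z-u_0(\cosh s-1)=\Re z-s_*^2e_1+\bigO(|z|^2),\qquad\xi=\frac s{\sinh s}\,\xi_*=\xi_*+\bigO(|z|^{3/2}),
\]
where $s/\sinh s=1$ if $s=0$. By \eqref{gammaim} and \eqref{saddle1}, $\gamma(-is)=z$. At $\theta=-is$ we have $\tau=-is_*$ and $\varrho=\bigO(|z|^{1/2})$. Lemmas \ref{lem:twosided}(a) and \ref{lem:expand}(b) give
\begin{align*}
V(z)-b\cdot\Re z&\le-\Im W(x,\xi,-is_*)+\bigO(|z|^2)\\
&=s_*(|\xi|^2-x_1)-\tfrac23s_*^3+\bigO(|z|^2)=\Phi(z)+\bigO(|z|^2),
\end{align*}
where the last step uses \eqref{saddle1}.

For the lower bound, take the balanced ellipse $(0,u(v),v)$ with $v=2\lambda\xi_*$. By Lemma \ref{lem:expand}(b) and \eqref{id2}, for small $z$ and $\theta$,
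\begin{align*}
\Psi(z,\theta)&=b\cdot z+iW(0,\xi_*,\tau)+i(\xi_*-\tau e_1)\cdot(z-a(\xi_*,\tau))+\bigO(|z|^2+|\theta|^4)\\
&=b\cdot z+i\Theta(z,\xi_*,\tau)+\bigO(|z|^2+|\theta|^4).
\end{align*}
We set $\theta=-is/\lambda$, where $s\ge0$ is now a free small parameter, and use \eqref{id3} and \eqref{saddle2}:
\[
G_z(s/\lambda)\ge b\cdot\Re z+\Phi(z)+\tfrac13|s-s_*|^3-C(|z|^2+s^4).
\]
Since $s^4\le C(|z|^2+|s-s_*|^4)$, there is $s_0>0$ such that, for all small $z$,
\begin{equation}\label{Glower}
G_z(s/\lambda)\ge b\cdot\Re z+\Phi(z)+\tfrac16|s-s_*|^3-C|z|^2,\qquad0\le s\le s_0.
\end{equation}
In particular $G_z(s_0/\lambda)\ge s_0^3/6-o(1)$ as $z\to0$. On the other hand, \eqref{tangent} gives $G_z(0)\le Q(\Re z)+C|\Im z|=o(1)$. So $G_z(s_0/\lambda)>G_z(0)$ for small $z$, and by convexity the infimum of $G_z$ is attained in $[0,s_0/\lambda]$. Lemma \ref{lem:twosided}(b) and \eqref{Glower} now give the lower bound in \eqref{goal}.
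\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:twosided}]
(a) Let $p\in\cP_n$ with $|p|\le e^{nQ}$ on $\R^d$. Since $p\circ\gamma$ is a trigonometric polynomial of degree at most $n$, the product $p(\gamma(\theta))e^{-ng(\theta)}$ is a holomorphic function of $e^{-i\theta}$ in the unit disc. Its modulus is at most $1$ on the circle, and hence inside.

(b) Since $\eta_0=0$, the function $g-i\theta-\eta\cdot\gamma$ is a power series in $e^{-i\theta}$. We can therefore expand
\begin{equation}\label{generating}
e^{n\Psi(z,\theta)}=e^{n(g-\eta\cdot\gamma)}\sum_{k\ge0}\frac{(n\,\eta(\theta)\cdot z)^k}{k!}=\sum_{j\ge0}P_j(z)\,e^{i(n-j)\theta}.
\end{equation}
The power $(\eta\cdot z)^k$ is divisible by $e^{-ik\theta}$, so $P_j$ does not change if the exponential series is truncated at $k=j$. Thus $P_j$ is a polynomial of degree at most $j$. It is a Fourier coefficient of $e^{n\Psi}$, so \eqref{tangent} gives $|P_j|\le e^{nQ}$ on $\R^d$. By \eqref{Vt}, $|P_j(z)|\le e^{nV_{j/n}(z)}$ for all $z\in\C^d$.

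Fix $z$. By Lemma \ref{lem:rough}(a) there is $\sigma\ge0$ with $V_t(z)\le V(z)+\sigma(t-1)$ for all $t\ge0$. For $s>\sigma$, summing \eqref{generating} over the degrees gives
\[
e^{nG_z(s)}\le\sum_{j\ge0}e^{nV(z)+\sigma(j-n)}e^{(n-j)s}=\frac{e^{n(V(z)+s-\sigma)}}{1-e^{\sigma-s}}.
\]
Take $n$-th roots, let $n\to\infty$, and then let $s\searrow\sigma$. We obtain $G_z(\sigma)\le V(z)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:expand}]
Let $\gamma_0$ be the segment with parameters $(0,u_0,0)$. At this point $\cL=-1$ and $\partial_u\cL=0$. Since $\sin\theta\cot\frac\theta2=1+\cos\theta$, \eqref{dL} gives $\partial_v^2\cL=M$. An integration by parts, using $(1-\cos\theta)^{-1}=-\frac d{d\theta}\cot\frac\theta2$, gives
\[
\partial_x\cL=\frac1{2\pi}\int_{-\pi}^\pi\frac{\nabla Q(\gamma_0)-b}{1-\cos\theta}\,d\theta=\frac1{2\pi}\int_{-\pi}^\pi\nabla^2Q(\gamma_0)\,\gamma_0'\cot\frac\theta2\,d\theta=-Mu_0=-\lambda e_1.
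\]
As $\cL$ is even in $v$, Taylor's formula yields
\begin{equation}\label{Ltaylor}
1+\cL(x,u,v)=-\lambda x_1+\frac{|v|^2}{4\lambda}+\bigO(\varrho^4),\qquad\partial_v\cL(x,u,v)=\frac v{2\lambda}+\bigO(\varrho^3).
\end{equation}

(a) At $(0,u_0,0)$ we have $\partial_u^2\cL=\frac1{2\pi}\int_{-\pi}^\pi(1-\cos\theta)\nabla^2Q(\gamma_0)d\theta$. A null vector of this matrix would be annihilated by all the positive semidefinite matrices $\nabla^2Q(\gamma_0(\theta))$, and hence by $M$. So the matrix is invertible. By the implicit function theorem, $\partial_u\cL=0$ has a unique smooth solution $u(x,v)$ near $u_0$. It is even in $v$, so $u(0,v)=u_0+\bigO(|v|^2)$. By convexity in $u$ we have $T(x)=-\cL(x,u(x,0),0)$. This is smooth, and its gradient at $0$ is $\lambda e_1$.

(b) First let $\theta$ be real. From \eqref{ellipse} and \eqref{normal},
\[
\gamma=x+a(\xi,\tau)+\bigO(\varrho^4),\qquad\gamma'=2\lambda(\xi-\tau e_1)+\bigO(\varrho^3),\qquad-\gamma''=u_0+\bigO(\varrho^2).
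\]
In particular $\gamma=\bigO(\varrho^2)$, so $\Re g=b\cdot\gamma+\bigO(\varrho^4)$ and $\Re\eta=b+\bigO(\varrho^2)$. Inserting \eqref{Ltaylor} into \eqref{conj} and using \eqref{id1}, we find
\[
\Im\eta=\xi-\tau e_1+\bigO(\varrho^3),\qquad\frac d{d\theta}\Im g=\lambda\,\partial_\tau W(x,\xi,\tau)+\bigO(\varrho^4).
\]
Integrating the second relation from $0$ completes the proof for real $\theta$.

Each of the three remainders in the lemma is smooth in $(x,u,v,\theta)$ up to $\Im\theta=0$, and holomorphic in $\theta$ below the real line. For such a function, a bound $\bigO(\varrho^k)$ is equivalent to the vanishing of finitely many Taylor coefficients at $(0,u_0,0,0)$. By the Cauchy-Riemann equations, these coefficients are determined by the values for real $\theta$. The estimates therefore hold for $\Im\theta\le0$ as well.
\end{proof}

\end{document}
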